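\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\T{\mathcal{T}}
\def\E{\mathcal{E}}
\def\N{\mathcal{N}}
\def\M{\mathcal{M}}
\def\Q{\mathcal{Q}}
\def\F{\mathcal{F}}
\def\RR{\mathcal{R}}
\def\d{\delta}
\def\ep{\varepsilon}
\def\p{\partial}
\def\jt{\langle t\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Gravity water waves in 2D with vorticity]{Long term regularity of gravity water waves in 2D with vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
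The motion of deep water under gravity is governed by the free boundary incompressible Euler equations. We study these equations in two dimensions. The data consist of a small localized irrotational wave and an arbitrary smooth, compactly supported vorticity of size $\d$, which may reach the surface.

We prove that the solution stays smooth at least until time $c\,\d^{-1}\log\log(1/\d)$. This time does not depend on the amplitude of the wave, and it exceeds the turnover time $1/\d$ of the vorticity by an unbounded factor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Waves on the ocean travel over water that is in rotational motion. Wind, currents and breaking all produce vorticity, much of it close to the surface. The waves disperse, while the vorticity is carried by the fluid and stays behind.

The simplest model containing both effects is a two-dimensional ideal fluid of infinite depth. At time $t$ it fills the region $\Omega_t=\{X=(x,y)\in\R^2:y<h(t,x)\}$, with boundary $\Gamma_t$. Let $D_t=\p_t+v\cdot\nabla$. With gravity normalized to $1$, the velocity $v$, the pressure $p$ and the height $h$ satisfy
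\begin{equation}\label{euler}
\begin{cases}
D_tv+\nabla p+e_2=0,\qquad \dv v=0&\text{ in }\Omega_t,\\
p=0,\qquad \p_th=v_2-h_xv_1&\text{ on }\Gamma_t.
\end{cases}
\end{equation}
The vorticity $\omega=\p_xv_2-\p_yv_1$ solves $D_t\omega=0$. Small localized solutions with $\omega=0$ are known to be global. We ask how long they survive when vorticity is added.

\subsection{The main theorem}

A \emph{smooth state} is a pair $h\in H^\infty(\R)$, $v\in H^\infty(\Omega)$ with $\dv v=0$. A solution of \eqref{euler} is \emph{smooth} if $h$ and $v(t,x,z+h(t,x))$ are $C^\infty$ in time with values in every $H^k$.

Let $J(a,b)=(-b,a)$ and $\nabla^\perp=J\nabla$. We split the velocity as
\begin{equation}\label{hodge}
v=\nabla\phi+u,\qquad u=\nabla^\perp\Psi\in L^2,\qquad \Delta\Psi=\omega,\qquad \Psi|_\Gamma=0.
\end{equation}
Then $\phi$ is harmonic and $u$ is tangent to $\Gamma$. The \emph{wave part} of the state is $U=(h,\psi)$, where $\psi(x)=\phi(x,h(x))$ is defined modulo constants. With $D=-i\p_x$ and $\Lambda=|D|^{1/2}$ we set
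\[
\|U\|_s:=\|h+i\Lambda\psi\|_{H^s},\qquad |U|_r:=\|h+i\Lambda\psi\|_{W^{r,\infty}}.
\]
Let $G(h)\psi=(\phi_y-h_x\phi_x)|_\Gamma$. If $\omega=0$, then \eqref{euler} reduces to
\begin{equation}\label{ww}
\p_tU=\N(U):=\Big(G(h)\psi,\ -h-\frac{\psi_x^2}{2}+\frac{(G(h)\psi+h_x\psi_x)^2}{2(1+h_x^2)}\Big).
\end{equation}

\begin{definition}\label{wavedef}
Let $N:=5000$, $\jt:=1+t$ and $S:=\frac12t\p_t+x\p_x$. An $\ep$-wave is a global solution $U^*=(h^*,\psi^*)$ of \eqref{ww} such that, for all $t\geq0$,
\begin{equation}\label{wave}
\|U^*(t)\|_{N+2}+\jt^{1/2}|U^*(t)|_{20}+\jt^{-1/100}\|(Sh^*,S\psi^*_x)(t)\|_{H^1}\leq\ep.
\end{equation}
\end{definition}

All small and localized irrotational data generate $\ep$-waves. Precisely, let $g_0=h_0+i\Lambda\psi_0$. Ionescu and Pusateri \cite[Theorem 1.1]{IP} proved that the solution of \eqref{ww} is global and satisfies bounds stronger than \eqref{wave}, with $\ep\lesssim\ep_0$, whenever
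\begin{equation}\label{IPdata}
\|g_0\|_{H^{2N+2}}+\|x\p_xg_0\|_{H^{N+1}}+\big\|(|\xi|^{1/100}+|\xi|^{N+19})\widehat{g_0}\big\|_{L^\infty}+\big\||X|\nabla^2\phi_0\big\|_{H^N(\Omega_0)}\leq\ep_0
\end{equation}
and $\ep_0$ is small enough. We can now state our result.

\begin{theorem}\label{MainThm}
There are absolute constants $\bar\ep,c>0$, and for each $R\geq1$ a constant $\bar\d(R)>0$, with the following property. Let $(h_0,v_0)$ be a smooth state whose wave part is the initial value of an $\bar\ep$-wave $U^*$; for instance, assume \eqref{IPdata} with $\ep_0$ small. Suppose that its vorticity satisfies
\begin{equation}\label{smallvort}
\supp\omega_0\subseteq\{|X|\leq R\},\qquad\|\omega_0\|_{H^{N-1}(\Omega_0)}\leq\d,\qquad 0<\d\leq\bar\d(R).
\end{equation}
Then \eqref{euler} has a unique smooth solution with this initial state on $[0,T_\d]$, where
\begin{equation}\label{time}
T_\d:=\frac{c}{\d}\log\log\frac1\d.
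\end{equation}
On this interval
\begin{equation}\label{mainbounds}
\|h\|_{H^{N-1}}+\|v\|_{H^{N-1}}\lesssim\bar\ep,\qquad\|U-U^*\|_0\leq\d^{0.89},\qquad\|u\|_{H^{10}}\leq\d^{0.997}.
\end{equation}
\end{theorem}

\begin{remark}
(i) No sign, symmetry or shape is imposed on $\omega_0$, and $\omega_0$ need not vanish on the surface. The amplitude of the wave stays fixed as $\d\to0$. By \eqref{mainbounds}, the surface follows the irrotational wave throughout $[0,T_\d]$.

(ii) The factor $\log\log(1/\d)$ comes from the double exponential bound for $\nabla\omega$ in the slow time $\d t$. That rate is attained by the Euler equations in a disk \cite{KS}. We do not claim that solutions break down near $T_\d$, and global regularity remains open. The number $N$ is chosen to fit \cite{IP}; neither it nor the exponents in \eqref{mainbounds} are optimal.
\end{remark}

\subsection{Previous work on long-term regularity}

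For irrotational flows in two dimensions, Wu \cite{Wu1} proved almost global existence. Global solutions were then constructed by Ionescu--Pusateri \cite{IP} and Alazard--Delort \cite{AD}, and by another method in \cite{HIT,IT1}. In three dimensions global regularity is due to Germain--Masmoudi--Shatah \cite{GMS} and Wu \cite{Wu2}; see Ifrim--Pineau--Tataru \cite{IPT} for data that are not localized.

\subsubsection{Nontrivial vorticity}

Ionescu and Lie \cite{IL} introduced the principle that the lifespan of a small solution should depend only on the size $\d$ of its vorticity. They obtained the time $c/\d$ for the Euler--Maxwell system in three dimensions. Sun \cite{Sun} reached the same time for other models by comparison with an irrotational solution. Both works use waves whose decay is integrable in time.

For three-dimensional gravity waves, which decay like $t^{-1}$, Ginsberg and Pusateri \cite{GP} obtained the time $\d^{-1+}$, after earlier work of Ginsberg \cite{Gi}. Their vorticity lies in a weighted space and is required to vanish on the surface.

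In two dimensions the decay is only $t^{-1/2}$, and the long-term results concern special vorticities. For constant vorticity Ifrim and Tataru \cite{IT2} proved an $\ep^{-2}$ lifespan for data of size $\ep$; see also \cite{BMM,LMMT}. For a pair of point vortices moving away from the surface, Q.~Su \cite{Su} proved an $\ep^{-2}$ lifespan, and L.~Su, Q.~Su and S.~Wang \cite{SSW} recently proved global regularity. In these cases the vorticity has finitely many degrees of freedom. For general smooth vorticity we know of no earlier lifespan longer than the time $c/(\ep+\d)$ given by the local theory.

\subsection{Main ideas of the proof}

We start from the scheme of \cite{IL}. After the splitting \eqref{hodge} the equations have the form
\[
(\p_t+i\Lambda)U=O(U^2)+O(Uu)+O(u^2),\qquad\p_t\omega=O(U\nabla\omega)+O(u\nabla\omega).
\]
Waves do not create vorticity, so $u$ should keep a size close to $\d$. For $t\lesssim1/\d$ it is then as good as a function that decays like $1/t$. The obstacle is that $\int_0^t|U|\,ds\approx\ep t^{1/2}$. Every term linear in $U$ has to be removed from the growth rates of all the energies. This takes three ingredients.

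\begin{itemize}
\item \emph{An energy built from the pressure.} The vector-field $\T=\nabla^\perp p\cdot\nabla$ is divergence free, tangent to $\Gamma$, and close to $\p_x$. Its commutator with $D_t$ is generated by $D_tp$, which has no part linear in $U$. We show that
\[
\int_\Omega|\T^Nv|^2-\T^NX\cdot J\T^{N+1}X
\]
controls the top-order norm and grows at the rate $\|\nabla D_tp\|_{L^\infty}$. It needs no normal form correction, whatever the vorticity.

\item \emph{Vorticity estimates in a moving frame.} We complete $\T$ to a frame that commutes with $D_t$ up to errors quadratic in $U$ or linear in $\omega$. Near the vorticity the wave decays like $t^{-9/10}$, so the quadratic errors are integrable there. What is left is the logarithmic estimate of two-dimensional Euler flow.

\item \emph{Comparison with the irrotational wave.} We estimate $U-U^*$ in $L^2$ with a modified energy. The source terms lose derivatives, and one of them is critical at time $1/\d$. Strichartz estimates on intervals of length $t^{1/2}$ gain a factor $t^{-1/8}$, which overcomes both problems.
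\end{itemize}

Several tools are borrowed. The comparison with an irrotational solution is from \cite{Sun}, and a different normal form for the vorticity equation is used in \cite{GP}. On the surface of an irrotational flow, $\T$ and the quadratic nature of its commutator with $D_t$ appear in Wu's formulation \cite{Wu1}. Interior energies with tangential derivatives go back to \cite{CL}. Lemma \ref{linear} is an Eulerian version of the linearized estimate of \cite{HIT}, written in the good unknown of \cite{La}. The logarithmic inequality is that of \cite{BKM}, and summing Strichartz estimates over short intervals is a device of \cite{BC}. Lifespans with a $\log\log$ factor are familiar from the two-dimensional incompressible limit \cite{DH}.

\subsection{Organization}

Section \ref{prelims} contains the basic identities and the bootstrap proposition. Section \ref{lemmas} contains elliptic and decay estimates. In section \ref{energy} we control the vorticity and the top-order energy. In sections \ref{diffI} and \ref{diffII} we control $U-U^*$.

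\section{Preliminaries}\label{prelims}

\subsection{Main notations and definitions}

We write $\ep=\bar\ep$ and fix $\beta:=10^{-5}$. The constants $c$ and $\ep$ are chosen first, and $\d$ is then taken small depending on $\ep$ and $R$. In particular $T_\d\leq\d^{-1-\beta}$. Implicit constants are absolute, except in $\lesssim_R$. Functions on $\Gamma$ are regarded as functions of $x$. We let
\[
w=(\eta,\chi):=U-U^*,\qquad M(t):=\|h(t)\|_{H^N(\R)}+\|v(t)\|_{H^N(\Omega_t)}.
\]

\subsection{The equations on the surface}

Let $q:=p+y$ and $b:=\p_t\phi+|v|^2/2+q$. Since $v\cdot\nabla v=\nabla|v|^2/2+\omega Jv$, the momentum equation reads
\begin{equation}\label{bern}
\nabla b=-\p_tu-\omega Jv.
\end{equation}
As $u$ is tangent to $\Gamma$, we have $\p_th=G(h)\psi$. On $\Gamma$ we also have $\p_t\psi=b-h-|v|^2/2+\phi_y\p_th$, while the second component of $\N(U)$ equals $-h-|\nabla\phi|^2/2+\phi_yG(h)\psi$. Hence
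\begin{equation}\label{forced}
\p_tU=\N(U)+(0,f_\omega),\qquad f_\omega:=\big(b-u\cdot v+|u|^2/2\big)\big|_\Gamma.
\end{equation}

\subsection{The pressure vector-field}

Define
\[
\sigma:=\nabla^\perp q,\qquad\tau:=\nabla^\perp p=e_1+\sigma,\qquad\T:=\tau\cdot\nabla,\qquad\dot p:=D_tp,
\]
and let $A_{ij}=\p_jv_i$. Then
\begin{equation}\label{pressure}
D_tv=-\nabla q=J\sigma,\qquad\Delta q=-\dv(v\cdot\nabla v)=-\tr A^2,\qquad q|_\Gamma=h.
\end{equation}
The field $\tau$ is divergence free and tangent to $\Gamma$, and $\dot p|_\Gamma=0$.

We have $D_tA=-A^2-\nabla^2q$, and $\tr A^3=0$ because $A$ is a traceless $2\times2$ matrix. Thus $D_t\Delta p=2A:\nabla^2q$. Also $\Delta\dot p=D_t\Delta p+2A:\nabla^2q+\Delta v\cdot\nabla p$ and $\Delta v=\nabla^\perp\omega$. Therefore
\begin{equation}\label{pdot}
\Delta\dot p=4A:\nabla^2q-\T\omega=\dv(4\nabla q\cdot\nabla v-\omega\tau).
\end{equation}
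Since $\Delta(v\cdot\nabla q)=2A:\nabla^2q+\dv(v\Delta q-\omega\sigma)$, we also get
\begin{equation}\label{pdot2}
\Delta(\dot p-2v\cdot\nabla q)=\dv(-\omega e_1+\omega\sigma-2v\Delta q).
\end{equation}

Let $\{f,g\}:=\nabla^\perp f\cdot\nabla g$, so that $\T f=\{p,f\}$. Since $v$ and $\tau$ are divergence free, both $D_t$ and $\T$ obey the Leibniz rule for this bracket. Hence $[D_t,\T]f=\{\dot p,f\}$ and, by induction,
\begin{equation}\label{comm}
[D_t,\T^k]f=\sum_{i=0}^{k-1}\binom{k}{i+1}\{\T^i\dot p,\T^{k-1-i}f\}.
\end{equation}
Taking $k=1$ and $f=X$ gives
\begin{equation}\label{tau}
D_t\tau=A\tau+\nabla^\perp\dot p.
\end{equation}

\subsection{The main bootstrap proposition}

\begin{proposition}\label{bootstrap}
Let $(h,v)$ be a smooth solution on $[0,T]$, $T\leq T_\d$, with data as in Theorem \ref{MainThm}. Assume that on $[0,T]$
\begin{equation}\label{boot}
M(t)\leq\d^{-\beta},\qquad\|w(t)\|_0\leq\d^{0.89}.
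\end{equation}
Then \eqref{mainbounds} holds on $[0,T]$, and
\begin{equation}\label{boot2}
M(t)\leq\d^{-\beta}/2,\qquad\|w(t)\|_0\leq\d^{0.89}/2.
\end{equation}
\end{proposition}

We take from the literature the standard local theory for \eqref{euler}, including persistence of regularity, in the following form. \emph{A smooth state with $\|h\|_{H^{N-1}}+\|v\|_{H^{N-1}}$ sufficiently small generates a unique smooth solution on a time interval of length $1$.} The Taylor sign condition is automatic for such states. See \cite{Na,ITT,Li,CS,ZZ} for local existence with vorticity, and \cite{WZZZ,IPTT} for continuation criteria.

At $t=0$ we have $w=0$ and $M\lesssim\ep$; see Remark \ref{initial}. Theorem \ref{MainThm} therefore follows from Proposition \ref{bootstrap} by continuity. The proposition itself is the combination of Lemma \ref{conseq}, Proposition \ref{topenergy} and Proposition \ref{diffprop}.

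\section{Some lemmas}\label{lemmas}

\subsection{Products}

\begin{lemma}\label{products}
Let $\Omega=\{y<h(x)\}$ with $\|h_x\|_{L^\infty}\leq1$.

(i) If $s\in\{0,1/2\}$ and $a_1+\dots+a_l=n$, then
\[
\|\nabla^{a_1}f_1\cdots\nabla^{a_l}f_l\|_{H^s}\lesssim_{n,l}\sum_i\|f_i\|_{H^{n+s}}\prod_{k\neq i}\|f_k\|_{L^\infty}.
\]

(ii) If $Y$ is a smooth bounded divergence free field tangent to $\Gamma$, then
\[
\Big|\int_\Omega f\,Y\cdot\nabla g\Big|\lesssim\|Y\|_{L^\infty}\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.
\]
\end{lemma}

\begin{proof}
Stein's extension operator reduces (i) to $\R^2$. There it follows from the H\"older and Gagliardo--Nirenberg inequalities, preceded by the fractional Leibniz rule if $s=1/2$. The form in (ii) is antisymmetric. It is thus bounded by $\|Y\|_{L^\infty}$ on both $L^2\times H^1$ and $H^1\times L^2$, and we interpolate.
\end{proof}

\subsection{Elliptic estimates}

Let $\HH=\{(x,z):z<0\}$ and $g^e:=e^{z|D|}g$. A Littlewood--Paley decomposition gives
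\begin{equation}\label{flat}
\begin{gathered}
\|\nabla g^e\|_{H^s}\approx\|\Lambda g\|_{H^s},\qquad\|\nabla g^e\|_{W^{1,4}}\lesssim\|g\|_{W^{2,4}},\\
\|\nabla g^e\|_{W^{r,\infty}}\lesssim\|\Lambda g\|_{W^{r+1,\infty}}\lesssim\|g\|_{W^{r+2,\infty}}.
\end{gathered}
\end{equation}
Let $\Pi=\nabla\Delta^{-1}\dv$, where $\Delta^{-1}$ is the Dirichlet inverse on $\HH$. By reflection and Calder\'on--Zygmund theory, $\|\Pi F\|_{L^m}\lesssim m\|F\|_{L^m}$ for $2\leq m<\infty$. The operator $\Pi$ commutes with $\p_x$, and normal derivatives are recovered from the equation. So $\Pi$ is bounded on $W^{r,2}$ and $W^{r,4}$, and
\begin{equation}\label{Pi}
\|\Pi F\|_{H^s}\lesssim\|F\|_{L^2}+\|\dv F\|_{H^{s-1}},\qquad s\geq1.
\end{equation}

Assume that $\|h\|_{H^{N-1/2}}\lesssim\ep$. We flatten $\Omega$ by setting
\[
\rho:=e^{z\sqrt{1+D^2}}h,\qquad f^\flat(x,z):=f(x,z+\rho(x,z)).
\]
We have $\|\rho\|_{H^{s+1/2}}\lesssim\|h\|_{H^s}$ and $\|\rho\|_{W^{r+1,\infty}}\lesssim\|h\|_{W^{r+2,\infty}}$. In particular $\|f^\flat\|_{H^s(\HH)}\approx\|f\|_{H^s(\Omega)}$ for $0\leq s\leq N$. For a vector field $F$ let
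\begin{equation}\label{piola}
\widetilde F:=\big((1+\rho_z)F_1^\flat,\ F_2^\flat-\rho_xF_1^\flat\big).
\end{equation}
Then $\dv\widetilde F=(1+\rho_z)(\dv F)^\flat$ and $\widetilde F\cdot\nabla(f^\flat)=(1+\rho_z)(F\cdot\nabla f)^\flat$.

\begin{lemma}\label{elliptic}
Assume $\|h\|_{H^{N-1/2}}\lesssim\ep$. Let $\Delta f=\dv F$ in $\Omega$ and $f|_\Gamma=g$, where $h$, $\nabla f$ and $F$ are in $H^\infty$.

(i) For $r\leq18$ and $m\in\{2,4\}$,
\[
\|(\nabla f)^\flat-\nabla g^e-\Pi F^\flat\|_{W^{r,m}}\lesssim\|h\|_{W^{r+2,\infty}}\big(\|\nabla g^e\|_{W^{r,m}}+\|F\|_{W^{r,m}}\big).
\]

(ii) If $F=0$ and $r\leq14$, then
\[
\|(\nabla f)^\flat-\nabla g^e\|_{W^{r,\infty}}\lesssim\|h\|_{W^{r+2,\infty}}\|\Lambda g\|_{W^{r+3,\infty}}+\|h\|_{W^{r+4,\infty}}^2\|\Lambda g\|_{H^{r+2}}.
\]

(iii) For $1\leq s\leq N-1$,
\[
\|(\nabla f)^\flat-\nabla g^e\|_{H^s}\lesssim\|F\|_{L^2}+\|\dv F\|_{H^{s-1}}+\ep\|\Lambda g\|_{H^s}.
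\]
The same holds for $s=N-1/2$ with $\|h\|_{H^N}\|\nabla f\|_{L^\infty}$ added on the right.

(iv) The map $h\mapsto G(h)$ is analytic from a neighborhood of $0$ in $W^{5,\infty}$ to the bounded operators $\{\Lambda g\in H^3\}\to H^2$. Moreover
\[
\Big|\int g'\,(G(h)-|D|)g\,dx\Big|\lesssim\|h\|_{W^{2,\infty}}\|\Lambda g\|_{L^2}\|\Lambda g'\|_{L^2}
\]
for any two functions $g,g'$.
\end{lemma}

\begin{proof}
The flattened equation is $\dv((I+\M)\nabla(f^\flat))=\dv\widetilde F$. Equivalently,
\begin{equation}\label{fixed}
\nabla(f^\flat)=\nabla g^e+\Pi\widetilde F-\Pi(\M\nabla(f^\flat)),\qquad
\M=\begin{pmatrix}\rho_z&-\rho_x\\-\rho_x&\frac{\rho_x^2-\rho_z}{1+\rho_z}\end{pmatrix}.
\end{equation}
Also $(\nabla f)^\flat=(I+\M')\nabla(f^\flat)$, where $\M'$, like $\M$, is a smooth function of $\nabla\rho$ that vanishes at $0$.

Multiplication by such a function has norm $\lesssim\|h\|_{W^{r+2,\infty}}$ on $W^{r,m}$, which gives (i). It has norm $\lesssim\ep$ on $H^s$ for $0\leq s\leq N-1$. For $s=N-1/2$ we have instead $\|\M Y\|_{H^s}\lesssim\ep\|Y\|_{H^s}+\|h\|_{H^N}\|Y\|_{L^\infty}$. Together with \eqref{Pi}, these facts give (iii).

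For (ii) we iterate \eqref{fixed} once. Let $\M_1$ be the part of $\M$ linear in $\rho$. A calculation gives $-\dv(\M_1\nabla g^e)=\Delta(\rho\,\p_zg^e)$. Hence
\[
\nabla(f^\flat)=\nabla g^e+\nabla\big[\rho\,\p_zg^e-(h|D|g)^e\big]+O_{H^{r+2}}\big(\|h\|_{W^{r+4,\infty}}^2\|\Lambda g\|_{H^{r+2}}\big).
\]
We conclude by \eqref{flat} and Sobolev embedding.

Finally, $G(h)g$ is the trace of $e_2\cdot(I+\M)(I+\Pi\M)^{-1}\nabla g^e$, and the Neumann series converges in $H^3(\HH)$. This proves analyticity. By Green's formula the integral in (iv) equals $\int_\HH\M\nabla(f^\flat)\cdot\nabla (g')^e$, where $f$ is the harmonic extension of $g$. The last bound follows.
\end{proof}

\subsection{The irrotational wave}

Let $v^*$ be the velocity of $U^*$, and let $(V,B)$ be its trace on the surface $y=h^*$.

\begin{lemma}\label{reference}
We have $\|(V,B)\|_{W^{10,\infty}}\lesssim\ep\jt^{-1/2}$, $\|B\|_{H^{N-2}}\lesssim\ep$, and
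\begin{equation}\label{refquad}
\|(v^*)^\flat-\nabla(\psi^*)^e\|_{W^{10,\infty}}+\|\p_th^*-|D|\psi^*\|_{W^{10,\infty}}+\|\p_t\psi^*+h^*\|_{W^{10,\infty}}\lesssim\ep^2\jt^{-1},
\end{equation}
where the flattening is that of $h^*$. Moreover
\begin{equation}\label{refloc}
\sum_{1\leq r\leq3}|\nabla^r(\psi^*)^e(t,x,z)|\lesssim\jt^{-9/10}\qquad\text{for }|x|\leq\jt^{3/4},\ z\leq0.
\end{equation}
\end{lemma}

\begin{proof}
We drop the stars. All claims before \eqref{refloc} follow from Lemma \ref{elliptic} (ii), (iii) and the identities $h_t=B-h_xV$ and $\psi_t+h=Bh_t-(V^2+B^2)/2$.

For \eqref{refloc} we may assume $t\geq2$. By the definition of $S$,
\[
h_t=\frac2t(Sh-xh_x),\qquad\psi_{xt}=\frac2t(S\psi_x-x\psi_{xx}).
\]
The second identity, \eqref{wave} and \eqref{refquad} give $|h_x|\lesssim t^{-0.99}+|x|t^{-3/2}$. We insert this in the first identity and use \eqref{refquad} again. For $|x|\leq t$ we obtain
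\begin{equation}\label{Dpsi}
\big||D|\psi(t,x)\big|\lesssim t^{-0.99}+x^2t^{-5/2}.
\end{equation}
For $|x|\geq t$ the same bound follows directly from \eqref{wave}.

Let $P_j$ be the projection to horizontal frequencies $\approx2^j$. Then $P_j\nabla^r\psi^e(\cdot,z)$ is the convolution of $|D|\psi$ with a kernel bounded by $C2^{rj}(1+2^j|x|)^{-4}$, uniformly in $z\leq0$. For $|x|\leq\jt^{3/4}$, \eqref{Dpsi} therefore gives
\[
|P_j\nabla^r\psi^e|\lesssim2^{(r-1)j}\big(t^{-0.99}+2^{-2j}t^{-5/2}\big).
\]
The sum over $t^{-4/5}\leq2^j\leq t^{1/30}$ is $O(t^{-9/10})$. For the other $j$ we use the bound $|P_j\nabla^r\psi^e|\lesssim t^{-1/2}\min(2^{j/2},2^{-17j})$, which follows from \eqref{wave}. The sum is again $O(t^{-9/10})$.
\end{proof}

\subsection{Consequences of the bootstrap assumptions}

From now on we assume the hypotheses of Proposition \ref{bootstrap}, and $t\in[0,T]$. We often use $\jt\lesssim\d^{-1-\beta}$ to turn powers of $\d$ into decay.

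\begin{lemma}\label{conseq}
(i) We have
\begin{gather}
\|h\|_{H^{N-1/2}}+\|v\|_{H^{N-1}}+\|\sigma\|_{H^{N-1}}\lesssim\ep,\label{small}\\
\|w\|_{N-1/2}\lesssim\d^{-2\beta},\qquad\|w\|_{10}\leq\d^{0.888},\qquad\|u\|_{H^{10}}\leq\d^{0.997}.\label{tiny}
\end{gather}

(ii) We have
\begin{gather}
|U|_9+\|v\|_{W^{2,\infty}}+\|\sigma\|_{W^{2,\infty}}\lesssim\ep\jt^{-1/2},\label{decay}\\
\sum_{r\leq2}|\nabla^rv|\lesssim\jt^{-0.9}+|w|_5\lesssim\jt^{-0.87}\qquad\text{for }|x|\leq\jt^{3/4}.\label{local}
\end{gather}

(iii) There is $t_R$, depending only on $R$, such that for $t\geq t_R$
\begin{equation}\label{far}
\supp\omega\subseteq\{|x|\leq\jt^{3/4}/4\},\qquad|u|+|\nabla u|\lesssim_R\d\jt^{-1}\ \text{ on }\Gamma\cap\{|x|\geq\jt^{3/4}\}.
\end{equation}
\end{lemma}

\begin{proof}
(i) Since $0.89/(2N)>2\beta$, interpolation in \eqref{boot} bounds $\|\eta\|_{H^{N-1/2}}$ by a positive power of $\d$. This proves the bound on $h$, so Lemma \ref{elliptic} applies.

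The flow preserves area. Hence $|\supp\omega|\lesssim R^2$, and $\|\omega\|_{L^m}\lesssim\d$ uniformly in $2\leq m\leq\infty$. Since $\|v\|_{L^\infty}\lesssim\d^{-\beta}$, the support of $\omega$ lies in $\{|X|\leq\d^{-2}\}$. The Green function of $\Omega$ is dominated by that of $\{y<1\}$, so
\begin{equation}\label{green}
|\Psi(X)|\lesssim\int_\Omega\log\Big(1+\frac{4(1-y)(1-y')}{|X-X'|^2}\Big)|\omega(X')|\,dX'.
\end{equation}
It follows that $\|u\|_{L^2}^2=-\int\Psi\omega\lesssim_R\d^2\log(1/\d)$.

We apply Lemma \ref{elliptic} (iii) to $\Psi$, with $F=-Jv$, first for $s=2$ and then for $s=N-1/2$. This gives $\|u\|_{L^\infty}\lesssim\d^{-\beta}$ and $\|u\|_{H^{N-1/2}}\lesssim\d^{-2\beta}$. The same bounds hold for $\nabla\phi=v-u$. The same lemma, applied to $\phi$, then gives $\|\Lambda\psi\|_{H^{N-1/2}}\lesssim\d^{-2\beta}$. This proves the first bound in \eqref{tiny}.

Interpolation with the $L^2$ bounds proves the other two. It also bounds $\|w\|_{N-1}$ and $\|u\|_{H^{N-1}}$ by positive powers of $\d$. Lemma \ref{elliptic} (iii) with $s=N-1$, applied to $\phi$ and then to \eqref{pressure}, completes the proof of \eqref{small}.

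(ii) The bound on $|U|_9$ follows from \eqref{wave} and \eqref{tiny}. By Lemma \ref{elliptic} (ii),
\[
v^\flat=\nabla(\psi^*)^e+\nabla\chi^e+u^\flat+O_{W^{2,\infty}}(\ep^2\jt^{-1}).
\]
With \eqref{flat}, \eqref{refloc} and \eqref{tiny}, this gives both estimates for $v$. Next, $\|v\cdot\nabla v\|_{H^4}\lesssim\|v\|_{L^\infty}\|v\|_{H^5}$. So Lemma \ref{elliptic} (i) gives $\|(\nabla q)^\flat-\nabla h^e\|_{H^4}\lesssim\ep^2\jt^{-1/2}$, and the bound on $\sigma$ follows.

(iii) By \eqref{decay}, $\supp\omega\subseteq\{|X|\leq R+C\jt^{1/2}\}$, which proves the first claim. In the region $|x|\geq\jt^{3/4}/2$, $y\geq-3$, the bound \eqref{green} now gives $|\Psi|\lesssim_R\d\jt^{1/2}\jt^{-3/2}$. There $\Psi$ is harmonic and vanishes on $\Gamma$. Boundary Schauder estimates give the second claim.
\end{proof}

\begin{remark}\label{initial}
By \eqref{wave}, Lemma \ref{elliptic} (iii) holds for the surfaces $h^*(t)$ with $N+1$ in place of $N$. Thus $\|v^*\|_{H^N}\lesssim\ep$. At $t=0$, \eqref{green} gives $\|u_0\|_{L^2}\lesssim_R\d$, and the same lemma with $F=-Ju_0$ gives $\|u_0\|_{H^N}\lesssim_R\d$. So $M(0)\lesssim\ep$.

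Also, $(h^*,v^*)$ is the smooth solution with data $(h_0,\nabla\phi_0)$. It satisfies \eqref{boot} with $w=0$ and $\omega=0$, so our estimates apply to it as well.
\end{remark}

\section{Energy estimates}\label{energy}

Let
\[
K(t):=10+\d^{-1}\big(\|\nabla\omega(t)\|_{L^4}+\|\nabla\omega(t)\|_{L^\infty}\big),\qquad\mu(t):=\ep^2\jt^{-1}+\d\log K(t).
\]
The function $\mu$ will be the growth rate of both energies in this section.

\subsection{The material derivative of the pressure}

\begin{lemma}\label{pdotlemma}
We have
\begin{align}
\|\nabla\dot p\|_{H^s}&\lesssim\jt^{-1/2}+\|\omega\|_{H^s},\qquad s\in\{N-2,N-1\},\label{p1}\\
\|\nabla\dot p\|_{L^\infty}&\lesssim\mu(t),\label{p2}\\
|\nabla\dot p|&\lesssim\jt^{-5/4}+\d\log K(t)\qquad\text{for }|x|\leq\jt^{3/4}/4.\label{p3}
\end{align}
For the irrotational solution, $\|\nabla\dot p^*\|_{L^\infty}\lesssim\ep^2\jt^{-1}$.
\end{lemma}

\begin{proof}
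For \eqref{p1} we apply Lemma \ref{elliptic} (iii) to \eqref{pdot}, and use Lemma \ref{products} (i), \eqref{small} and \eqref{decay}.

For the pointwise bounds let $g:=(v\cdot\nabla q)|_\Gamma$. By Lemma \ref{conseq} and interpolation between $L^2$ and $L^\infty$,
\[
\|g\|_{W^{2,\infty}}\lesssim\ep^2\jt^{-1},\qquad\|g\|_{W^{2,4}}\lesssim\ep^2\jt^{-3/4},\qquad\|v\Delta q\|_{W^{1,4}}\lesssim\ep^3\jt^{-5/4}.
\]
Also $\|\omega\|_{W^{1,4}}\lesssim\d^{0.997}\lesssim\ep^2\jt^{-3/4}$. We apply Lemma \ref{elliptic} (i) to \eqref{pdot2}, with $r=1$ and $m=4$. Since $W^{1,4}\subset L^\infty$,
\begin{equation}\label{pexp}
(\nabla\dot p)^\flat=2\big(\nabla(v\cdot\nabla q)\big)^\flat-2\nabla g^e-\Pi(\omega^\flat e_1)+O_{L^\infty}(\ep^2\jt^{-5/4}).
\end{equation}

Averaging over balls of radius $\lambda\leq1$ and using $W^{1,4}\subset C^{1/2}$, we have
\[
\|f\|_{L^\infty}\lesssim\lambda^{-2/m}\|f\|_{L^m}+\lambda^{1/2}\|f\|_{W^{1,4}}.
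\]
Take $f=\Pi(\omega^\flat e_1)$, $\lambda=K^{-2}$ and $m=\log K$. Then $\|f\|_{L^m}\lesssim m\d$ and $\|f\|_{W^{1,4}}\lesssim\d K$, so $\|f\|_{L^\infty}\lesssim\d\log K$. This term is absent for the irrotational solution. The first two terms in \eqref{pexp} are $O(\ep^2\jt^{-1})$ by \eqref{decay} and \eqref{flat}. This proves \eqref{p2} and the last claim.

Now let $|x|\leq\jt^{3/4}/4$. The first term in \eqref{pexp} is $O(\jt^{-1.37})$ by \eqref{decay} and \eqref{local}. Use a smooth cutoff to write $g=g_1+g_2$, with $g_1$ supported in $|x|\leq\jt^{3/4}$ and $g_2$ in $|x|\geq\jt^{3/4}/2$. Then $|\nabla g_1^e|\lesssim\|g_1\|_{W^{2,\infty}}\lesssim\jt^{-1.37}$. The gradient of the Poisson kernel is $O(|x-x'|^{-2})$, so $|\nabla g_2^e|\lesssim\jt^{-3/4}\|g\|_{L^\infty}$. This proves \eqref{p3}.
\end{proof}

\subsection{Control of the vorticity}

\begin{proposition}\label{vortprop}
If $c$ is small enough, then
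\begin{equation}\label{logK}
\sup_{[0,T]}\log K+\d\int_0^T\log K\,dt\lesssim_R\big(\log(1/\d)\big)^{1/2},
\end{equation}
and
\begin{equation}\label{vorttop}
\|\omega(t)\|_{H^{N-1}}\leq\d^{1-\beta/4}\jt^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} Let $\tau':=2e_2-J\tau=e_2+\nabla q$, and set $\T_1=\T$ and $\T_2=\tau'\cdot\nabla$. For any vector field $Y$ we have $[D_t,Y\cdot\nabla]=(D_tY-AY)\cdot\nabla$.

Write $A=\Sigma+\frac\omega2J$. The matrix $\Sigma$ is symmetric and traceless, so $J\Sigma=-\Sigma J$. By \eqref{tau},
\[
D_t\tau'-A\tau'=\nabla\dot p-JA\tau-A\tau'=\nabla\dot p+\Sigma(J\tau-\tau')+\frac\omega2(\tau-J\tau').
\]
Since $J\tau-\tau'=-2\nabla q$ and $\tau-J\tau'=2e_1$, we obtain
\begin{equation}\label{frame}
[D_t,\T_j]=\gamma_j\cdot\nabla,\qquad\gamma_1=\nabla^\perp\dot p,\qquad\gamma_2=\nabla\dot p-2\Sigma\nabla q+\omega e_1.
\end{equation}
Let $\gamma=(\gamma_1,\gamma_2)$. Lemmas \ref{conseq} and \ref{pdotlemma} give
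\begin{equation}\label{gamma}
\|\gamma\|_{L^\infty}\lesssim\mu,\qquad\|\gamma\|_{H^{N-2}}\lesssim\jt^{-1/2}+\|\omega\|_{H^{N-2}}.
\end{equation}
For $t\geq t_R$ they also give
\begin{equation}\label{gammaloc}
\|\gamma\|_{L^\infty(\supp\omega)}\lesssim\jt^{-5/4}+\d\log K.
\end{equation}

\textbf{Step 2.} We have $D_t\T_j\omega=\gamma_j\cdot\nabla\omega$ and $|\T_1\omega|+|\T_2\omega|\approx|\nabla\omega|$. We integrate along particle paths, using \eqref{gamma} for $t\leq t_R$ and \eqref{gammaloc} afterwards. This gives
\[
\log K(t)\leq C_R+C_1\d\int_0^t\log K(s)\,ds,
\]
where $C_1$ is absolute. Hence $\log K(t)\leq C_Re^{C_1\d t}$. We choose $c=1/(2C_1)$, and \eqref{logK} follows from \eqref{time}.

As a consequence, given an absolute constant $C$, we can take $\ep$ and then $\d$ so small that
\begin{equation}\label{growth}
\Big(\sup_{[0,T]}K\Big)^N\exp\Big(C\int_0^T\mu\,dt\Big)\leq\d^{-\beta/8}.
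\end{equation}

\textbf{Step 3.} Let $W(t)^2$ be the sum of $\|\T_{j_1}\cdots\T_{j_k}\omega\|_{L^2}^2$ over all words of length $k\leq N-1$. By \eqref{small} and Lemma \ref{products} (i), $W\approx\|\omega\|_{H^{N-1}}$. By \eqref{frame}, $D_t\T_{j_1}\cdots\T_{j_k}\omega$ is a sum of terms
\[
\nabla^a\gamma\cdot\nabla^{a'}\nabla\omega\cdot\prod_l\nabla^{a_l}\sigma,\qquad a+a'+\sum_la_l=k-1.
\]
So Lemma \ref{products} (i) and \eqref{gamma} give
\[
W'\lesssim\mu W+\d K\big(\jt^{-1/2}+\|\omega\|_{H^{N-2}}\big).
\]
By interpolation and Young's inequality, $K\|\omega\|_{H^{N-2}}\lesssim W+K^{N-1}\|\omega\|_{L^2}$. Since $\d\leq\mu$ and $\d\lesssim\jt^{-1/2}$, we obtain $W'\lesssim\mu W+\d K^N\jt^{-1/2}$. Finally $W(0)\lesssim\d$, so \eqref{vorttop} follows from Gronwall's inequality and \eqref{growth}.
\end{proof}

\subsection{The total energy of the system}

\begin{proposition}\label{topenergy}
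We have $M(t)\leq\d^{-\beta}/2$ on $[0,T]$.
\end{proposition}

\begin{proof}
Let $\nu:=\T^Nv$ and $\theta:=\T^NX=\T^{N-1}\sigma$, and define
\begin{equation}\label{E}
\E(t):=\int_{\Omega_t}|\nu|^2-\theta\cdot J\T\theta.
\end{equation}

\textbf{Step 1.} We first show that
\begin{equation}\label{coerc}
\E=\|\p_x^Nv\|_{L^2}^2+\|\p_x^Nh\|_{L^2}^2+O(\ep M^2).
\end{equation}
Lemma \ref{products} (i) and \eqref{small} give $\nu=\p_x^Nv+O_{L^2}(\ep M)$. Lemma \ref{elliptic} (iii), applied to \eqref{pressure}, gives
\begin{equation}\label{sigmatop}
\sigma^\flat=\nabla^\perp h^e+O_{H^{N-1/2}}(\ep M),\qquad\|\sigma\|_{H^{N-1/2}}\lesssim M.
\end{equation}
In the flat variables $\T$ becomes $(1+\rho_z)^{-1}\widetilde\tau\cdot\nabla$, which has the form $\p_x+Y\cdot\nabla$ with $\|Y\|_{H^{N-1}}\lesssim\ep$. By Lemma \ref{products} (i),
\[
\theta^\flat=\theta_0+O_{H^{1/2}}(\ep M),\qquad\theta_0:=\nabla^\perp\p_x^{N-1}h^e.
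\]
In particular $\|\theta\|_{H^{1/2}}\lesssim M$.

The fields $\widetilde\tau$ and $e_1$ are divergence free and tangent to $\p\HH$, and they differ by $O_{L^\infty}(\ep)$. By Lemma \ref{products} (ii),
\[
-\int_\Omega\theta\cdot J\T\theta=-\int_\HH\theta^\flat\cdot J(\widetilde\tau\cdot\nabla\theta^\flat)=-\int_\HH\theta_0\cdot J\p_x\theta_0+O(\ep M^2).
\]
Since $\dv\theta_0=0$, the main term equals
\[
-2\int_\HH\theta_{0,2}\,\p_x\theta_{0,1}=\int_\HH\p_z(\theta_{0,2}^2)=\|\p_x^Nh\|_{L^2}^2.
\]
This proves \eqref{coerc}.

The relations $\p_yv_1=\p_xv_2-\omega$ and $\p_yv_2=-\p_xv_1$ give $|\nabla^Nv|\lesssim|\p_x^Nv|+|\nabla^{N-1}\omega|$. By \eqref{vorttop}, $\|\omega\|_{H^{N-1}}\leq1$. With \eqref{small}, we conclude that
\begin{equation}\label{coerc2}
|\E|\lesssim M^2,\qquad M^2\lesssim|\E|+1.
\end{equation}

\textbf{Step 2.} We claim that
\begin{equation}\label{increment}
|\E'|\lesssim\|\nabla\dot p\|_{L^\infty}M^2+\|(\nabla v,\nabla\sigma)\|_{L^\infty}\|\nabla\dot p\|_{H^{N-1}}M.
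\end{equation}
Let $\kappa:=\T^{N-1}\dot p$. Then $\kappa|_\Gamma=0$ and $\|\nabla\kappa\|_{L^2}\lesssim\|\nabla\dot p\|_{H^{N-1}}$. We apply $\T^N$ to $D_tv=J\sigma$ and to $D_tX=v$. By \eqref{comm},
\[
D_t\nu=J\T\theta+\RR_1,\qquad D_t\theta=\nu+\nabla^\perp\kappa+\RR_2,
\]
where
\[
\RR_1=\sum_{i=0}^{N-1}\binom{N}{i+1}\{\T^i\dot p,\T^{N-1-i}v\},\qquad\RR_2=\sum_{i=0}^{N-2}\binom{N}{i+1}\{\T^i\dot p,\T^{N-2-i}\sigma\}.
\]
The operator $J\T$ is symmetric on $L^2(\Omega)$. So the two terms $\pm2\int\nu\cdot J\T\theta$ in $\E'$ cancel, and
\begin{equation}\label{Eprime}
\E'=2\int\nu\cdot\RR_1-2\int\RR_2\cdot J\T\theta-\int\theta\cdot J\{\dot p,\theta\}-2\int\nabla\kappa\cdot\T\theta.
\end{equation}

Each term of $\RR_1$ is a product of derivatives of $\nabla\dot p$, of $\nabla v$, and of copies of $\sigma$, of total order $N-1$. The terms of $\RR_2$ have the same form, with $\nabla\sigma$ in place of $\nabla v$ and total order $N-2$. By Lemma \ref{products} (i) and \eqref{sigmatop},
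\[
\|\RR_1\|_{L^2}+\|\RR_2\|_{H^{1/2}}\lesssim\|\nabla\dot p\|_{L^\infty}M+\|(\nabla v,\nabla\sigma)\|_{L^\infty}\|\nabla\dot p\|_{H^{N-1}}.
\]
With Lemma \ref{products} (ii) for $Y=\tau$, this controls the first two integrals in \eqref{Eprime}. The field $\nabla^\perp\dot p$ is also divergence free and tangent to $\Gamma$. So the third integral is $O(\|\nabla\dot p\|_{L^\infty}M^2)$.

For the fourth integral we use that $\dv\T\theta$ is quadratic. Indeed, $\{f,y\}=\p_xf$ and $\{x,f\}=\p_yf$. Applying $\T^{N+1}$ to the identity $\{x,y\}=1$ therefore gives
\[
\dv\T\theta=-\sum_{j=1}^N\binom{N+1}{j}\{\T^{j-1}\sigma_1,\T^{N-j}\sigma_2\}.
\]
Since $\kappa$ vanishes on $\Gamma$,
\[
\int\nabla\kappa\cdot\T\theta=-\int\kappa\dv\T\theta,\qquad\int\kappa\{f,g\}=\int f\{g,\kappa\}=\int g\{\kappa,f\}.
\]
In each bracket we use the last identity to remove a derivative from the factor with more copies of $\T$. By Lemma \ref{products} (i),
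\[
\Big|\int\nabla\kappa\cdot\T\theta\Big|\lesssim\|\nabla\kappa\|_{L^2}\sum_{\substack{a+a'=N-1\\a\geq a'}}\big\||\T^a\sigma|\,|\nabla\T^{a'}\sigma|\big\|_{L^2}\lesssim\|\nabla\dot p\|_{H^{N-1}}\|\nabla\sigma\|_{L^\infty}\|\sigma\|_{H^{N-1}}.
\]
This proves \eqref{increment}.

\textbf{Step 3.} By \eqref{increment}, \eqref{decay}, Lemma \ref{pdotlemma}, \eqref{vorttop} and \eqref{boot},
\[
|\E'|\lesssim\mu M^2+\big(\jt^{-1}+\d^{1-\beta/4}\big)\d^{-\beta}.
\]
The integral of the last term over $[0,T_\d]$ is at most $\d^{-4\beta/3}$. By \eqref{coerc2},
\[
M(t)^2\lesssim\d^{-4\beta/3}+\int_0^t\mu M^2\,ds.
\]
Gronwall's inequality and \eqref{growth} give $M^2\lesssim\d^{-3\beta/2}$, which proves the proposition.
\end{proof}

\section{Improved control of the wave part, I: the linearized equation}\label{diffI}

\subsection{The good unknown}

By \eqref{forced},
\[
\p_tw=d\N(U^*)w+\Q+(0,f_\omega),\qquad\Q:=\int_0^1(1-s)\,\p_s^2\N(U^*+sw)\,ds.
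\]
We use the shape derivative formula $dG(h^*)[\eta]\psi^*=-G(h^*)(B\eta)-\p_x(V\eta)$, see \cite{La}. Let $\zeta:=\chi-B\eta$. The components of $d\N(U^*)w$ are then
\[
L_1=G(h^*)\zeta-\p_x(V\eta),\qquad L_2=-\eta-V\chi_x+BV\eta_x+BL_1.
\]
It follows that
\begin{equation}\label{lin}
\begin{cases}
\p_t\eta+\p_x(V\eta)-G(h^*)\zeta=f_1:=\Q_1,\\
\p_t\zeta+V\p_x\zeta+a\eta=f_2:=\Q_2-B\Q_1+f_\omega.
\end{cases}
\end{equation}
Here $a:=1+B_t+VB_x$ is the trace of $\tau_1^*$. On the surface $\tau^*=a(1,h^*_x)$, so \eqref{tau} shows that $a_t+Va_x-aV_x$ is the trace of $-\p_y\dot p^*$. By \eqref{decay} and Lemma \ref{pdotlemma},
\begin{equation}\label{taylor}
\|a-1\|_{L^\infty}\lesssim\ep\jt^{-1/2},\qquad\|a_t+Va_x-aV_x\|_{L^\infty}\lesssim\ep^2\jt^{-1}.
\end{equation}

Define
\[
Z:=\eta+i\Lambda\zeta,\qquad\F(t):=\|f_1(t)\|_{L^2}+\|\Lambda f_2(t)\|_{L^2}.
\]
Then $Z(0)=0$. By Lemma \ref{reference} and \eqref{tiny},
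\begin{equation}\label{Zw}
\begin{gathered}
\|Z\|_{L^2}\lesssim\d^{0.888},\qquad\|Z\|_{H^{N-3}}\lesssim\d^{-2\beta},\\
|w|_5\lesssim\|Z\|_{W^{6,\infty}},\qquad\|w\|_0\lesssim\|Z\|_{L^2}+\|\eta\|_{H^1}.
\end{gathered}
\end{equation}
We also have $\|V\zeta_x\|_{H^{-1/2}}\lesssim\|V\|_{W^{1,\infty}}\|\Lambda\zeta\|_{L^2}$. Together with \eqref{lin}, \eqref{taylor} and Lemma \ref{elliptic} (iv), this gives
\begin{equation}\label{Zeq}
(\p_t+i\Lambda)Z=\RR,\qquad\|\RR\|_{H^{-1}}\lesssim\ep\jt^{-1/2}\|Z\|_{L^2}+\F.
\end{equation}

\subsection{The source terms}

\begin{lemma}\label{source}
We have $\F(t)\lesssim_R\d^{0.997}\jt^{-0.9}+\d^{0.888}|w(t)|_5$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We estimate $\Q$. Let $(h_s,\psi_s)=U^*+sw$, $g_s:=G(h_s)\psi_s$, and $\ell:=|w|_5+\jt^{-1/2}\|w\|_6$. Then
\[
\p_sg_s=dG(h_s)[\eta]\psi_s+G(h_s)\chi,\qquad\p_s^2g_s=d^2G(h_s)[\eta,\eta]\psi_s+2\,dG(h_s)[\eta]\chi.
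\]
By Lemma \ref{elliptic} (iv) and \eqref{decay}, $G(h_s)\chi=|D|\chi+O_{H^2}(\jt^{-1/2}\|w\|_3)$. The same lemma then gives
\[
\|g_s\|_{H^2}\lesssim1,\quad\|\p_sg_s\|_{H^2}\lesssim\|w\|_6,\quad\|\p_sg_s\|_{W^{1,\infty}}\lesssim\ell,\quad\|\p_s^2g_s\|_{H^2}\lesssim\ell\|w\|_6.
\]
Apart from the linear term $-h_s$, the vector $\N(h_s,\psi_s)$ is a smooth function of $(\p_xh_s,\p_x\psi_s,g_s)$. By the chain rule and \eqref{tiny},
\[
\|\Q\|_{H^1}\lesssim\ell\|w\|_6\lesssim\d^{0.888}|w|_5+\d^{1.776}\jt^{-1/2}.
\]
The last term is $O(\d^{0.997}\jt^{-0.9})$.

\textbf{Step 2.} We estimate $f_\omega$. Differentiating \eqref{hodge} in time gives
\[
\Delta\p_t\Psi=-\dv(\omega v),\qquad\p_t\Psi|_\Gamma=u_1\p_th.
\]
By Lemma \ref{elliptic} (i), $\|\p_tu\|_{L^2}\lesssim\|\omega v\|_{L^2}+\|u_1\p_th\|_{H^1(\Gamma)}$. Recall that $\p_th=v_2-h_xv_1$. We use \eqref{bern}, \eqref{forced} and the trace inequality $\|\Lambda(b|_\Gamma)\|_{L^2}\lesssim\|\nabla b\|_{L^2}$ to get
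\[
\|\Lambda f_\omega\|_{L^2}\lesssim\|\omega v\|_{L^2(\Omega)}+\|u\otimes v\|_{H^1(\Gamma)}+\|u\|_{H^2(\Omega)}^2.
\]
For $t\leq t_R$ the right side is $O(\d^{0.997})$, which suffices.

Let $t\geq t_R$. The region $|x|\leq\jt^{3/4}$ contains $\supp\omega$, and there we use \eqref{local} and \eqref{tiny}. On the rest of $\Gamma$ we use \eqref{far} and $\|v\|_{H^1(\Gamma)}\lesssim1$. This gives
\[
\|\Lambda f_\omega\|_{L^2}\lesssim_R\d^{0.997}\big(\jt^{-0.9}+|w|_5\big)+\d\jt^{-1}+\d^{1.994},
\]
and the lemma follows.
\end{proof}

\subsection{The modified energy}

\begin{lemma}\label{linear}
There is an absolute constant $C$ such that
\[
\|Z(t)\|_{L^2}\lesssim\jt^{C\ep^2}\int_0^t\F(s)\,ds.
\]
\end{lemma}

\begin{proof}
In this proof all coefficients and domains are those of $U^*$, and we drop the stars.

\textbf{Step 1.} Let $f$ be the harmonic extension of $\zeta$ to $\Omega$, and set
\[
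\E_0:=\frac12\int_\R a\eta^2+\frac12\int_\Omega|\nabla f|^2\approx\|Z\|_{L^2}^2.
\]
The derivative of the first term is
\[
\int a\eta\big(\eta_t+\p_x(V\eta)\big)+\frac12\int(a_t+Va_x-aV_x)\eta^2.
\]
Since $D_t\nabla f=\nabla D_tf-A^T\nabla f$, the derivative of the second term is
\[
\int(\zeta_t+V\zeta_x)\,G(h)\zeta-\int_\Omega\nabla f\cdot A\nabla f.
\]
We add these and use \eqref{lin} and \eqref{taylor}. In the last integral we flatten the domain. We have $A^\flat=\nabla^2\psi^e+O_{L^\infty}(\ep^2\jt^{-1})$ by \eqref{refquad}, and $(\nabla f)^\flat=\nabla\zeta^e+O_{L^2}(\ep\jt^{-1/2}\|Z\|_{L^2})$ by Lemma \ref{elliptic} (i). Therefore
\begin{equation}\label{E0}
\E_0'=-\mathcal{C}+O\big(\ep^2\jt^{-1}\|Z\|_{L^2}^2+\F\|Z\|_{L^2}\big),\qquad\mathcal{C}:=\int_\HH\nabla\zeta^e\cdot(\nabla^2\psi^e)\nabla\zeta^e.
\end{equation}

Let $g_+$ be the projection of $g$ to positive frequencies. Then $|D|\zeta=2\operatorname{Re}|D|\zeta_+$ and $\zeta_x=-2\operatorname{Im}|D|\zeta_+$. Integration by parts gives
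\begin{equation}\label{cubic}
\mathcal{C}=\int_\R\psi_x\zeta_x|D|\zeta+\frac12|D|\psi\big((|D|\zeta)^2-\zeta_x^2\big)=4\operatorname{Re}\int_\R|D|\psi\,(|D|\zeta_+)^2.
\end{equation}

\textbf{Step 2.} Suppose that $g_1$ and $g_2$ have only positive frequencies. Then the part of $g_1g_2$ at frequencies $\leq2^j$ involves only frequencies $\leq2^j$ of each factor. Decomposing $g_0$ dyadically, we obtain
\begin{equation}\label{tri}
\Big|\int g_0g_1g_2\Big|\lesssim\|g_0\|_{W^{5,\infty}}\|g_1\|_{H^{-2}}\|g_2\|_{H^{-2}}.
\end{equation}
Define
\[
\E_1:=\operatorname{Re}\int_\R2(|D|h)\,\eta_+^2+4(|D|\psi)\,\eta_+\,|D|\zeta_+.
\]
By \eqref{tri}, $|\E_1|\lesssim\ep\|Z\|_{L^2}^2$.

We first compute $\E_1'$ with the linear equations $h_t=|D|\psi$, $\psi_t=-h$, $\eta_t=|D|\zeta$ and $\zeta_t=-\eta$. The two terms containing $(|D|h)\eta_+|D|\zeta_+$ cancel, and we are left with
\[
\operatorname{Re}\int2(|D|^2\psi)\eta_+^2-4(|D|\psi)\,\eta_+|D|\eta_++4(|D|\psi)(|D|\zeta_+)^2.
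\]
Since $|D|(\eta_+^2)=2\eta_+|D|\eta_+$, this equals $\mathcal{C}$.

The true equations differ from the linear ones by the errors in \eqref{refquad} and \eqref{Zeq}. By \eqref{tri}, these errors contribute at most
\[
C\ep^2\jt^{-1}\|Z\|_{L^2}^2+C\ep\jt^{-1/2}\|\RR\|_{H^{-1}}\|Z\|_{L^2}.
\]
With \eqref{E0} and \eqref{Zeq}, we get $\E_0+\E_1\approx\|Z\|_{L^2}^2$ and
\[
|(\E_0+\E_1)'|\lesssim\ep^2\jt^{-1}\|Z\|_{L^2}^2+\F\|Z\|_{L^2}.
\]
Since $Z(0)=0$, the lemma follows from Gronwall's inequality.
\end{proof}

\section{Improved control of the wave part, II: dispersion}\label{diffII}

The bound $|w|_5\lesssim\d^{0.888}$ is too weak to be used in Lemma \ref{source}. We improve it on average in time.

\begin{lemma}\label{average}
We have $\displaystyle\int_0^T|w(t)|_5\,dt\lesssim_R\d^{0.01}$.
\end{lemma}

\begin{proof}
By stationary phase, $\|e^{-it\Lambda}P_jg\|_{L^\infty}\lesssim2^{3j/4}|t|^{-1/2}\|g\|_{L^1}$. The $TT^*$ argument gives $\|e^{-it\Lambda}P_jg\|_{L^4_tL^\infty_x}\lesssim2^{3j/8}\|P_jg\|_{L^2}$. Summing over $j\in\mathbb{Z}$, we obtain
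\begin{equation}\label{strich}
\|e^{-it\Lambda}g\|_{L^4_tL^\infty_x}\lesssim\|g\|_{H^1}.
\end{equation}

By \eqref{Zw}, \eqref{Zeq}, \eqref{tiny} and Lemma \ref{source}, $\|\RR\|_{H^{-1}}\lesssim_R\d^{0.888}\jt^{-1/2}$. Let $Z_1:=(1+D^2)^{-1}Z$ and $I_n:=[n^2,(n+1)^2]\cap[0,T]$ for $0\leq n\leq T^{1/2}$. The integral of $\jt^{-1/2}$ over $I_n$ is $O(1)$. So Duhamel's formula and \eqref{strich} give
\[
\|Z_1\|_{L^4(I_n;L^\infty)}\lesssim\|Z(n^2)\|_{H^{-1}}+\|\RR\|_{L^1(I_n;H^{-1})}\lesssim_R\d^{0.888}.
\]
By H\"older's inequality,
\[
\int_0^T\|Z_1\|_{L^\infty}\,dt\lesssim_R\d^{0.888}\sum_{n\leq T^{1/2}}(1+n)^{3/4}\lesssim\d^{0.888}T_\d^{7/8}\leq\d^{0.012}.
\]

We now split $Z$ at frequency $\lambda:=\d^{-1/4000}$. By Bernstein's inequality and \eqref{Zw},
\[
|w|_5\lesssim\lambda^8\|Z_1\|_{L^\infty}+\lambda^{10-N}\|Z\|_{H^{N-3}}\lesssim\d^{-0.002}\|Z_1\|_{L^\infty}+\d^{1.24}.
\]
Integration over $[0,T]$ proves the lemma.
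\end{proof}

\begin{proposition}\label{diffprop}
We have $\|w(t)\|_0\leq\d^{0.89}/2$ on $[0,T]$.
\end{proposition}

\begin{proof}
Lemmas \ref{source} and \ref{average} give
\[
\int_0^T\F\,dt\lesssim_R\d^{0.997}T_\d^{0.1}+\d^{0.898}\lesssim\d^{0.896}.
\]
By Lemma \ref{linear}, $\|Z\|_{L^2}\leq\d^{0.895}$ if $\ep$ and then $\d$ are small enough. Interpolation with $\|\eta\|_{H^N}\lesssim\d^{-\beta}$ gives $\|\eta\|_{H^1}\lesssim\d^{0.894}$. By \eqref{Zw}, $\|w\|_0\lesssim\d^{0.894}$, and the proposition follows.
\end{proof}

Propositions \ref{topenergy} and \ref{diffprop} give \eqref{boot2}. The bounds \eqref{mainbounds} are contained in \eqref{boot} and Lemma \ref{conseq}. This proves Proposition \ref{bootstrap}, and with it Theorem \ref{MainThm}.

\end{document}
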